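\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{assums}[thm]{Assumptions}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\Hf}{\boldsymbol H}
\newcommand{\xf}{\boldsymbol x}
\newcommand{\eps}{\varepsilon}
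\newcommand{\di}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\avg}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}

\title{The hard edge of random Gram matrices beyond mean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Gram matrices $XX^*$ where the rows and columns of $X$ are indexed by two Poisson processes in dimension $d$ and the variances decay with the distance. The intensity is fixed and arbitrary, so the model has no small parameter. For the Gaussian variance profile and $d\ge5$, we prove that the density of states gives mass of order $\sqrt E$ to $[0,E]$, like the Marchenko--Pastur law. The local density of states has bounded positive and negative moments down to the optimal scale, and the eigenvectors at the hard edge are delocalized. The $\sqrt E$ law fails for $d=4$. For general profiles and $d\ge3$, we prove an infrared bound and show that the hard edge is not localized at any intensity.
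\end{abstract}

\section{Introduction}

Let $X$ be a large matrix with independent, centered entries of variances $s_{kq}$. If all variances are small, the eigenvalue density of the \emph{random Gram matrix} $XX^*$ is close to the \emph{self-consistent density of states}. This measure is determined by the Dyson equation
\begin{equation}\label{eq:Dyson}
-\frac1{m_k}=\zeta-\sum_q s_{kq}\Big(1+\sum_l s_{lq}m_l\Big)^{-1},\qquad \Im\zeta>0 .
\end{equation}
Alt \cite{Alt} showed that, under irreducibility and regularity assumptions, its only singularities away from zero are square roots and cubic roots. At zero, the \emph{hard edge}, square matrices with a sufficiently connected profile have the $E^{-1/2}$ singularity of the Marchenko--Pastur law \cite{AEK}. Zero blocks in the profile can produce other exponents \cite{KR}.

In the applications to wireless communication, the rows and columns are receivers and transmitters, and $s_{kq}$ decays with their distance. In a network of fixed density, a typical row then has a bounded number of significant entries, and \eqref{eq:Dyson} is no longer valid. It is natural to ask whether the \emph{true} density of states still has the singularity that \eqref{eq:Dyson} predicts.

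The linearization
\begin{equation}\label{eq:H}
\Hf=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}
\end{equation}
turns this into a question about the band center of a short-range random operator with chiral symmetry. In low dimension the mean-field singularity is not expected to survive. Chains have Dyson's logarithmic singularity \cite{Dyson,KV}, and an anomalous divergence is predicted in the plane \cite{Gade,MDH}. In higher dimension the question is tied to Anderson localization. For Hermitian band matrices of large width, the averaged density of states was controlled in \cite{DPS}, and delocalization was proved for widths that grow with the volume, see \cite{DYYY,LY} and the references therein. These results use a small parameter. In a different direction, Ostrovsky et al.\ \cite{OPK} suggested, from a sigma model in the plane, that random vacancies prevent localization at the band center even when the disorder is strong.

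In this paper, the rows and the columns sit at the points of two independent Poisson processes of arbitrary intensity. For the Gaussian profile, we show that the Marchenko--Pastur behaviour at the hard edge holds in dimension $d\ge5$, both on average and at individual sites, and that it fails for $d=4$. For a large class of profiles and $d\geq3$, we show that the imaginary part of the resolvent stays positive at the band center. This is an analogue, for $d\ge3$, of the effect suggested in \cite{OPK}.

We do not expand around \eqref{eq:Dyson}. Our main object is the change of $\log\det(\eta+\ii\Hf)$ when a row or a column is inserted at a given point. This random function behaves like a Kantorovich potential for matching the two point processes. For optimal matchings, the Laplacian of the potential is approximately the difference of the two counting measures. This ansatz is due to Caracciolo et al.\ \cite{CLPS} and was made rigorous in \cite{AST,GHO}. It explains the critical dimension, since the inverse Laplacian of white noise has bounded large-scale fluctuations exactly when $d\ge5$.

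The main new ingredient is a proof of this Poisson equation for determinants, in expectation under monotone changes of measure. On large scales it follows from a Ward identity, which is a local form of the statistical tilt symmetry of disordered elastic systems \cite{SVBO}. On small scales, a count of equations and unknowns yields a Monge--Amp\`ere inequality. The two steps together give all exponential moments of the potential. For general profiles we use an analogue of the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}, in which plurisubharmonicity replaces reflection positivity.

\section{Main results}

Let $\T=\R^d/L\mathbb Z^d$ and let $|x|$ be the distance of $x\in\T$ from zero. Let $\cX$ and $\cY$ be independent Poisson processes on $\T$ of intensity $\lambda>0$. Given a profile $s_0\colon\R^d\to(0,\infty)$, we set
\[
s(x)=\sum_{n\in\mathbb Z^d}s_0(x+Ln),\qquad X_{xy}=s(x-y)^{1/2}\,\xi_{xy}\quad\text{for }x\in\cX,\ y\in\cY,
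\]
where the $\xi_{xy}$ are independent standard complex Gaussian variables.

\begin{assums}
We consider two conditions on the profile.
\begin{itemize}
\item[\textbf{(A)}] The function $s_0$ is even, $\log s_0(x)+\alpha|x|^2$ is convex for some $\alpha>0$, and $\int s_0^\beta<\infty$ for some $\beta\in(0,1)$.
\item[\textbf{(G)}] The profile is Gaussian, $s_0(x)=e^{-|x|^2/2}$.
\end{itemize}
\end{assums}

Condition \textbf{(A)} covers \textbf{(G)}, the exponential profile $\exp(-\sqrt{1+|x|^2})$ and the power laws $(1+|x|^2)^{-a}$ with $a>d/2$. All constants may depend on the \emph{model parameters} $d$, $\lambda$ and $s_0$. They never depend on $L$ or on the spectral parameter $\eta$, for which we assume throughout that
\begin{equation}\label{eq:range}
L^{-d/2}\le\eta\le1 .
\end{equation}
With $U=\eta(XX^*+\eta^2)^{-1}$ and $V=\eta(X^*X+\eta^2)^{-1}$, the resolvent of \eqref{eq:H} is
\[
G=(\Hf-\ii\eta)^{-1}=\begin{pmatrix}\ii U&XV/\eta\\ VX^*/\eta&\ii V\end{pmatrix}.
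\]
The \emph{local densities of states} are $u_x=U_{xx}=\Im G_{xx}$ and $v_y=V_{yy}=\Im G_{yy}$. We write $\P^0$ for the law of the model with an additional row at $0$, and $\P^{0,y}$ if there is also an additional column at $y$. The \emph{density of states} is the probability measure
\[
\nu=\frac1{\lambda L^d}\,\E\sum_i\delta_{E_i},
\]
where the $E_i$ are the eigenvalues of $XX^*$.

\subsection{The hard edge for the Gaussian profile}

\begin{thm}[Marchenko--Pastur hard edge]\label{thm:main}
Assume \textbf{(G)}, let $d\ge5$ and let $\lambda>0$ be arbitrary.
\begin{itemize}
\item[(i)] (Local density of states) For every $a\in\R$ there is $C_a$ such that $\E^0u_0^a\le C_a$, uniformly in \eqref{eq:range}.
\item[(ii)] (Density of states) There are $c,C>0$ such that
\[
c\sqrt E\le\nu([0,E])\le C\sqrt E\qquad\text{for all }CL^{-d}\le E\le1 .
\]
\end{itemize}
\end{thm}

\begin{cor}[Delocalization]\label{cor:deloc}
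In the setting of Theorem \ref{thm:main}, let $\eps,D>0$. With probability at least $1-C_{\eps,D}L^{-D}$, every normalized eigenvector $\psi$ of $XX^*$ with eigenvalue $E$ satisfies
\[
\|\psi\|_\infty^2\le L^\eps\big(\sqrt E+L^{-d/2}\big).
\]
\end{cor}

The next proposition shows that both parts of Theorem \ref{thm:main} fail in dimension four.

\begin{pro}\label{pro:four}
Assume \textbf{(G)} and $d=4$. There is $c>0$ such that $\E^0u_0\ge\eta^{-c}$ for $L^{-2}\le\eta\le c$.
\end{pro}

\subsection{Absence of localization for general profiles}

In a localized phase, $\Im G_{xx}$ tends to zero with $\eta$, while the off-diagonal entries of $G$ at short distance do not (cf.\ \cite{SW}). This does not happen in our model.

\begin{thm}\label{thm:general}
Assume \textbf{(A)}, let $d\ge3$ and let $\lambda>0$ be arbitrary.
\begin{itemize}
\item[(i)] (Infrared bound) For all $R>0$,
\[
\frac1{R^d}\int_{|y|\le R}\E^{0,y}\log\Big(1+\frac{|G_{0y}|^2}{u_0v_y}\Big)\di y\le C\Big(\frac1{R^{d-2}}+\frac1{\eta^2L^d}\Big).
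\]
\item[(ii)] (Positivity) For every $\eps>0$ there are $R,c>0$ such that, for $L^{-d/2}\le\eta\le c$,
\[
\P^0\big(u_0v_y\ge c\text{ for some }y\in\cY\text{ with }|y|\le R\big)\ge1-\eps .
\]
\end{itemize}
\end{thm}

\begin{rem}
\begin{itemize}
\item[(i)] (Optimality) With probability bounded below, $|\cX|-|\cY|\ge L^{d/2}$, and then the kernel of $XX^*$ has at least this dimension. Hence Theorem \ref{thm:main}(i) fails for $\eta\ll L^{-d/2}$, and Corollary \ref{cor:deloc} is optimal at $E=0$ up to the factor $L^\eps$. The corollary bounds the diagonal of the projection onto the kernel by $L^{\eps-d/2}$. On the above event, a uniformly chosen unit vector of the kernel is therefore completely delocalized: $\|\psi\|_\infty^2\le L^{2\eps-d}$ with high probability.
\item[(ii)] (Other entries) The proof of Theorem \ref{thm:main} only uses that the normalized linear combinations of the $\xi_{xy}$ have variance one, sub-Gaussian tails and uniformly bounded densities on $\C$. By \cite{BC}, the last property holds as soon as $\xi_{xy}$ has a bounded density. So the theorem holds for all i.i.d.\ centered sub-Gaussian $\xi_{xy}$ with variance one and a bounded density on $\C$.
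\item[(iii)] (Scope) All results concern the hard edge. We prove nothing about delocalization at a fixed energy $E>0$, and we do not know whether Theorem \ref{thm:main} holds under \textbf{(A)}.
\end{itemize}
\end{rem}

\section{Inserting rows and columns}

\begin{convention}[Comparison relation]
We write $f\lesssim g$ if $f\le Cg$ for a constant $C$ that depends only on the model parameters and on fixed exponents. We write $f\sim g$ if $f\lesssim g\lesssim f$.
\end{convention}

In this section we assume \textbf{(A)}. By Jensen's inequality, $s_0(x)^\gamma\lesssim\int_{|x'-x|\le1}s_0^\gamma$ for $\gamma\in\{\beta,1\}$. Thus $s_0$ is bounded and integrable. Uniformly in $L$, the function $s$ is bounded by a constant $s^*\geq1$ and tends to zero as $|x|\to\infty$. Sums of log-convex functions are log-convex, so $\log s(x)+\alpha|x|^2$ is convex on $\R^d$.

We denote by $p_\tau$ the heat kernel on $\T$, with $\partial_\tau p_\tau=\Delta p_\tau$. For two functions $\phi$ and $f$ we write $\phi(f)=\int\phi f$.

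\subsection{Potentials, currents and monotonicity}

A configuration $\omega$ consists of $\cX$, $\cY$ and the $\xi_{xy}$. The letter $x$ stands for a row, $y$ for a column and $z$ for either. An integral $\int\di z$ runs over both kinds. We write $\omega+z$ for $\omega$ with $z$ inserted, and $\E_\xi$ for the expectation over the new entries. We set $D_zY=Y(\omega+z)-Y(\omega)$. The Mecke formula \cite{LP} reads
\[
\E\sum_{z\in\omega}Y(z,\omega)=\lambda\int\E\, Y(z,\omega+z)\di z .
\]
The law of $\omega$ is invariant under translations, under $x\mapsto-x$, and under exchanging rows and columns. We state most formulas for rows only.

By the Cauchy--Binet formula,
\begin{equation}\label{eq:Z}
Z=\det(\eta+\ii\Hf)=\sum_{\cI\subset\cX,\ \cJ\subset\cY,\ |\cI|=|\cJ|}|\det X_{\cI\cJ}|^2\,\eta^{|\cX|+|\cY|-2|\cI|} .
\end{equation}
We set $F=\log Z$. If $X_x$ is the inserted row vector, the Schur complement formula gives
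\begin{equation}\label{eq:Schur}
\begin{gathered}
Q_x:=\frac{Z(\omega+x)}{Z(\omega)}=\eta+X_xVX_x^*=\frac1{u_x(\omega+x)},\\
V(\omega+x)=V-\frac{VX_x^*X_xV}{Q_x},\qquad U(\omega+x)\ge U\oplus0 .
\end{gathered}
\end{equation}
We define the \emph{potentials}
\[
\phi_1(x)=\log\E_\xi Q_x=\log\Big(\eta+\sum_ys(x-y)v_y\Big),\qquad \Phi_1(x)=\E_\xi\log Q_x,
\]
and the sub-probability measure
\[
\avg{r}_x=e^{-\phi_1(x)}\sum_ys(x-y)v_y\,r(y).
\]
For columns, $\phi_2$, $\Phi_2$ and $\avg{\cdot}_y$ are defined in the same way. The variable $\theta_z=Q_z/\E_\xi Q_z$ is a convex combination of $1$ and of standard exponential variables. Jensen's inequality gives
\begin{equation}\label{eq:theta}
\E_\xi\theta_z^a\le\max\{1,\Gamma(1+a)\}\quad\text{for }a>-1,\qquad\text{and hence}\quad|\Phi_i-\phi_i|\lesssim1 .
\end{equation}

The \emph{current} $j_{xy}=\Re(X_{xy}G_{yx})$ satisfies $\sum_yj_{xy}=1-\eta u_x$ and $\sum_xj_{xy}=1-\eta v_y$. With
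\[
W(f)=\sum_xf(x)-\sum_yf(y),\qquad q(f)=\eta\sum_xf(x)u_x-\eta\sum_yf(y)v_y ,
\]
this yields the conservation law
\begin{equation}\label{eq:conservation}
W(f)-q(f)=\sum_{x,y}j_{xy}\big(f(x)-f(y)\big).
\end{equation}
In particular, $q(1)=W(1)$. For a real function $r$ on $\cY$, viewed as a diagonal matrix, \eqref{eq:Schur} gives
\[
J_x(r):=\sum_yj_{xy}(\omega+x)\,r(y)=\frac{\Re X_xrVX_x^*}{Q_x}.
\]
We have $J_x(r)^2\le X_xrVrX_x^*/Q_x$. The numerator is $e^{\phi_1(x)}\avg{r^2}_x$ times a convex combination of exponential variables. Therefore, H\"older's inequality and \eqref{eq:theta} imply
\begin{equation}\label{eq:J}
\E_\xi|J_z(r)|^a\lesssim\avg{r^2}_z^{a/2}\qquad\text{for }0<a<2 .
\end{equation}

We call $Y$ \emph{increasing} if $D_yY\ge0\ge D_xY$ for all values of the new entries. By \eqref{eq:Schur}, inserting a column increases $Q_x$, and inserting another row decreases it. So $\phi_1$, $\Phi_1$, $-\phi_2$ and $-\Phi_2$ are increasing. So are $-W(f)$ and $-q(f)$ for $f\ge0$.

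\begin{lem}[Harris inequality]\label{lem:Harris}
If $Y_1,Y_2\in L^2$ are increasing, then $\E Y_1Y_2\ge\E Y_1\,\E Y_2$.
\end{lem}

\begin{proof}
By truncation we may assume that both are bounded. Take a configuration of intensity $n\lambda$. Let $\omega$ and $\omega'$ be two conditionally independent thinnings of it, which keep each point with probability $1/n$. Conditionally on the large configuration, the inequality of Harris \cite{Harris} for product measures applies. It gives $\E Y_1(\omega)Y_2(\omega)\ge\E Y_1(\omega)Y_2(\omega')$. The common points of $\omega$ and $\omega'$ have intensity $\lambda/n$. Hence, as $n\to\infty$, the pair converges in total variation to two independent copies.
\end{proof}

\subsection{Gaussian domination}

Fix the points, and let $\cF(b)$ be the expectation of $F$ when $X_{xy}$ has variance $e^{b_{xy}}$. By \eqref{eq:Z}, $F$ is plurisubharmonic in the entries. Its average over their phases is therefore convex and nondecreasing in the logarithms of their moduli. Thus
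\begin{equation}\label{eq:convex}
\cF\text{ is convex and nondecreasing},\qquad \cF(b-t)\ge\cF(b)-t|\cX|\quad\text{for constants }t\ge0 .
\end{equation}
The last bound is read off from \eqref{eq:Z}. Moreover, $\partial\cF/\partial b_{xy}$ is the expectation of $j_{xy}$ given the points.

Let $D_0$ denote the insertion of a row at $0$. The functions $K_1(x)=-\E D_0D_xF$ and $K_2(y)=\E D_0D_yF$ on $\T$ are even and nonnegative.

\begin{pro}\label{pro:IR}
Let $K=K_1+K_2$ and $\hat K(k)=\int K(x)e^{-\ii k\cdot x}\di x$ for $k\in(2\pi/L)\mathbb Z^d$. Then
\[
\hat K(k)\le\frac{8\alpha}{\lambda|k|^2}\quad\text{for }k\ne0,\qquad \hat K(0)\lesssim\eta^{-2}.
\]
\end{pro}

\begin{proof}
Let $w(x)=|k|^{-1}k\sin(k\cdot x)$. Move each row $x$ to $x+\eps w(x)$ and each column $y$ to $y-\eps w(y)$. Let $e(\eps)$ be the resulting expectation of $F$. The average of the new $\log s(x-y)$ over $\pm\eps$ is at least its old value minus $4\alpha\eps^2$. Hence, by \eqref{eq:convex},
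\[
\tfrac12\big(e(\eps)+e(-\eps)\big)-e(0)\ge-4\alpha\eps^2\lambda L^d .
\]
The moved points form Poisson processes of intensity $\lambda(1+h)$. Here $h=\mp\eps|k|\cos(k\cdot x)+O(\eps^2)$, with the upper sign for the rows, and $h$ has integral zero for each kind. Expanding the density of the new law and using the Mecke formula, we get, for fixed $L$ and $\eta$,
\begin{align*}
e(\eps)-e(0)&=\lambda\int h(z)\,\E D_zF\di z+\frac{\lambda^2}2\iint h(z)h(z')\,\E D_zD_{z'}F\di z\di z'+O(\eps^3)\\
&=-\tfrac12\lambda^2\eps^2|k|^2L^d\hat K(k)+O(\eps^3).
\end{align*}
The linear term vanishes because $\E D_zF$ is constant. This proves the first bound.

Since $Q_0\ge\eta$, we have $\E|D_0D_zF|\le\eta^{-1}\E\sum_ys(y)|D_zv_y|$, where $v_y=0$ for an absent column. Monotonicity and $q(1)=W(1)$ give $\eta\sum_y|D_zv_y|\le1$. Integrating over $z$ and using translation invariance yields $\hat K(0)\le2\eta^{-2}\int s$.
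\end{proof}

\section{Increasing changes of measure}

In this section we assume \textbf{(G)} and $d\ge4$. We consider sequences of models and omit the index of the sequence.

\begin{defi}\label{def:adm}
An \emph{admissible sequence} consists of parameters $(L,\eta)$ as in \eqref{eq:range}, numbers $m\to\infty$ and $A\in[1,\sqrt m]$ with $m\lesssim\log L$, and increasing functions $H\ge0$ with $\E H=1$. With $S=Am$, we require
\[
\E H^4\le e^S,\qquad \E e^{A|\phi_1(0)|}\le e^S,\qquad \big(\E_\xi H(\omega+y)^{25}\big)^{1/25}\lesssim\E_\xi H(\omega+y).
\]
We write $\tP$ for the measure with density $H$.
\end{defi}

The definition allows the potential to be of order $m$ under $\tP$. The main result of this section is that it cannot be this large.

\begin{pro}\label{pro:key}
If $d\ge5$, then every admissible sequence satisfies $\tE\sup_{|x|\le\sqrt m}\phi_1(x)\le o(m)$.
\end{pro}

We start with some consequences of the definition. Since $\tP(\mathcal B)\le e^{S/4}\P(\mathcal B)^{3/4}$ and $S\le m^{3/2}$,
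\begin{equation}\label{eq:rare}
\P(\mathcal B)\le e^{-cm^{d/2}}\quad\text{implies}\quad\tP(\mathcal B)\to0 .
\end{equation}
By Jensen's inequality and the Laplace transform of a Poisson process, $\gamma\tE|W(f)|\le S+C\gamma^2\|f\|_2^2$ whenever $0<\gamma\le1/\|f\|_\infty$. Therefore
\begin{equation}\label{eq:W}
\tE|W(f)|\lesssim\sqrt S\,\|f\|_2+S\|f\|_\infty .
\end{equation}
For $m\le\tau\le L^2$ we use the weight $w_\tau(z)=\tau^{-d/2}(1+|z|/\sqrt\tau)^{-d-1}$. As $H$ is increasing, the Mecke formula gives
\begin{equation}\label{eq:influence}
\lambda\int w_\tau(z)\,\E|D_zH|\di z=-\tE W(w_\tau)\lesssim\sqrt S\,\tau^{-d/4}=o(1).
\end{equation}
The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:tail}
\tP\big(|\phi_i(x)|>3m+t\big)\lesssim e^{-(m+t)/2}\qquad\text{for all }x\in\T,\ t\ge0 .
\end{equation}

Next, we regard $\phi_1$ as a periodic function on $\R^d$ and $\avg{\cdot}_x$ as a measure on the periodic copies of the columns, with weights $e^{-\phi_1(x)}e^{-|x-y|^2/2}v_y$. Then $\phi_1(x)+|x|^2/2$ is convex, and
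\begin{equation}\label{eq:Laplace}
\avg{e^{h\cdot(y-x)}}_x\le\exp\big(\phi_1(x+h)-\phi_1(x)+|h|^2/2\big)\qquad\text{for }h\in\R^d .
\end{equation}
Let $\Xi_x=1+m^{-1}\sum_h|\phi_1(x+h)|$, where $h$ runs over $0,\pm\sqrt m\,e_1,\dots,\pm\sqrt m\,e_d$. We define $\Xi_y$ in the same way from $\phi_2$. By \eqref{eq:Laplace},
\begin{equation}\label{eq:displacement}
\big\langle\one\big(|\cdot-z|>\sqrt{dm}\,(\Xi_z+t)\big)\big\rangle_z\le2d\,e^{-mt}\qquad\text{for }t\ge0 .
\end{equation}
By \eqref{eq:tail}, all moments of $\Xi_z$ under $\tP$ are bounded. We also have
\begin{equation}\label{eq:Xi}
\int w_\tau(z)\,\E\big[H(\omega+z)\,\Xi_z^k\big]\di z\lesssim1\qquad\text{for every fixed }k .
\end{equation}
Indeed, the case $k=0$ follows from \eqref{eq:influence}. Moreover, $\lambda\int w_\tau\E H(\omega+z)^2\di z=\E[H^2\sum_zw_\tau(z)]\lesssim e^{S}$, so the proof of \eqref{eq:tail} applies to the measure in \eqref{eq:Xi}.

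\subsection{Small scales and the Monge--Amp\`ere inequality}

\begin{lem}[Flatness]\label{lem:flat}
For every admissible sequence and every fixed $R$, uniformly in $x_0\in\T$,
\[
\tE\sup_{|x-x_0|\le R\sqrt m}\big(|\phi_1(x)-\phi_1(x_0)|+|\phi_2(x)+\phi_1(x_0)|\big)=o(m).
\]
\end{lem}

\begin{proof}
Translates of admissible sequences are admissible, so we may take $x_0=0$. The functions $m^{-1}\phi_i(\sqrt m\,x)$ become convex after adding $|x|^2/2$. On a compact set, they and their Lipschitz constants are therefore controlled by finitely many point values. By \eqref{eq:tail}, their laws under $\tP$ are tight for locally uniform convergence, and their local suprema have bounded moments. Any limit $(\hat\phi_1,\hat\phi_2)$ satisfies $|\hat\phi_i|\le3$ and is thus globally Lipschitz. It suffices to show that $\hat\phi_1=-\hat\phi_2$ is almost surely constant in space.

\emph{Step 1: typical configurations.} Let $B,B'\subset\R^d$ be finite unions of closed rational boxes. Set $\cI=\cX\cap\sqrt mB$ and $\cJ=\cY\cap\sqrt mB'$. For $\psi\in\C^\cJ$, let $\sigma_x(\psi)^2=\sum_{y\in\cJ}s(x-y)|\psi_y|^2$. For each $\eps>0$, the following statements hold with $\tP$-probability tending to one.
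\begin{itemize}
\item[(a)] The numbers $m^{-d/2}|\cI|$ and $m^{-d/2}|\cJ|$ are within $\eps$ of $\lambda|B|$ and $\lambda|B'|$.
\item[(b)] $\sum_{y\in\cY}|\xi_{xy}|^2e^{-|x-y|}\le m^d$ for all $x\in\cI$.
\item[(c)] If $|B'|<|B|$, there is no $\psi\in\C^\cJ\setminus\{0\}$ with $|\sum_{y\in\cJ}X_{xy}\psi_y|\le e^{-\eps m}\sigma_x(\psi)$ for all $x\in\cI$.
\item[(d)] $\log u_x\le\sqrt m-\phi_1(x)$ for all $x\in\cI$.
\end{itemize}
Statements (a) and (b) follow from exponential moment bounds and \eqref{eq:rare}.

For (c), we may assume (b) and $|\cI|-|\cJ|\ge c|\cI|\geq c'm^{d/2}$. Put $\delta=e^{-\eps m}$ and choose $C_0$ with $s(x-y)\ge e^{-C_0m}$ on $\cI\times\cJ$. There is a set $\mathcal N\subset\C$ of cardinality $O(m\delta^{-2})$ such that each $\zeta$ in the unit disc is within $\delta(|\zeta|+e^{-C_0m})$ of $\mathcal N$. Suppose that $\psi$ violates (c) and $\|\psi\|_\infty=1$. Its approximation $\psi'\in\mathcal N^\cJ$ satisfies $\sigma_x(\psi-\psi')\le2\delta\sigma_x(\psi)$. By (b), $|\xi_{xy}|\le e^{o(m)}$ on $\cI\times\cJ$, so
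\[
\Big|\sum_{y\in\cJ}X_{xy}\psi'_y\Big|\le e^{o(m)}\delta\,\sigma_x(\psi')\qquad\text{for all }x\in\cI .
\]
For fixed points and fixed $\psi'\neq0$, this has $\P$-probability at most $(e^{o(m)}\delta^2)^{|\cI|}$. The union bound over $\psi'$ gives $e^{o(m)|\cI|}\delta^{2(|\cI|-|\cJ|)}$, and \eqref{eq:rare} applies.

For (d), monotonicity gives $u_xe^{\phi_1(x)}\le1/\theta_x$ in the configuration $\omega+x$, as well as $H(\omega+x)\le H(\omega)$. By the Mecke formula and \eqref{eq:theta}, (d) fails with $\tP$-probability $O(m^{d/2}e^{-\sqrt m/2})$.

Statements (a)--(c) also hold with rows and columns exchanged. We pass to a subsequence and use Skorokhod's theorem and the Borel--Cantelli lemma. We may then assume that, almost surely, the rescaled potentials converge locally uniformly and that, for all $B$, $B'$ and rational $\eps$, these statements hold eventually.

\emph{Step 2: the limits are subharmonic.} Let $\varphi(x)=\hat\phi_1(x)+|x|^2/2$, let $\partial\varphi$ be its subdifferential, and let $O=\{\hat\phi_1>\inf\hat\phi_1\}$. We claim that
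\begin{equation}\label{eq:MA}
|\partial\varphi(B)|\ge|B|\qquad\text{for all }B\subset O\text{ as in Step 1}.
\end{equation}
Otherwise the compact set $\partial\varphi(B)$ lies in the interior of some $B'$ with $|B'|<|B|$. For $x\in B$ and $y$ outside this interior, there is $h$ with $h\cdot y>\varphi(x+h)-\varphi(x)$. For large $y$ one of the vectors $\pm e_i$ works. By compactness, finitely many $h$ suffice for all $x$ and $y$, with a uniform margin. Hence \eqref{eq:Laplace} shows that $\avg{\one(y\notin\cJ)}_x$ is exponentially small in $m$, uniformly for $x\in\cI$. By \eqref{eq:displacement}, $\avg{e^{2|x-y|}}_x\le e^{o(m)}$. Also, $\log\eta\le\inf\phi_1$ and $B\subset O$. So there is a rational $\eps>0$ such that eventually
\[
\avg{e^{|x-y|}\one(y\notin\cJ)}_x\le e^{-4\eps m},\qquad\eta\le e^{\phi_1(x)-4\eps m}\qquad\text{for all }x\in\cI .
\]
Let $\psi\in\C^\cY$ be an auxiliary complex Gaussian vector with covariance $V$. We have $\E_\psi|(X\psi)_x|^2=(XVX^*)_{xx}\le\eta$. We estimate the columns outside $\cJ$ by the Cauchy--Schwarz inequality and (b), and find
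\[
\E_\psi\Big|\sum_{y\in\cJ}X_{xy}\psi_y\Big|^2\le e^{\phi_1(x)-3\eps m},\qquad\E_\psi\sigma_x(\psi)^2\ge\tfrac12e^{\phi_1(x)} .
\]
The variable $\sigma_x(\psi)^2/\E_\psi\sigma_x(\psi)^2$ obeys the moment bound \eqref{eq:theta}, and $|\cI|=O(m^{d/2})$. By Markov's inequality and a union bound, some $\psi$ violates (c). This proves \eqref{eq:MA}. By inner approximation, \eqref{eq:MA} holds for all open subsets of $O$.

Suppose that $\hat\phi_1$ is not subharmonic. Then there is a quadratic polynomial $P$ with $\Delta P<0$ such that $\hat\phi_1-P$ has a strict local maximum, equal to zero, at some point $x_1$. As $P$ has no local minimum, $x_1\in O$. The polynomial $P_1=P+|x|^2/2$ is convex because it touches $\varphi$ from above. For small $\delta>0$, let $O'\subset O$ be the set of points near $x_1$ where $\varphi>P_1-\delta$. If $y\in\partial\varphi(O')$, then $P_1(x)-x\cdot y$ attains its minimum over $\overline{O'}$ inside $O'$. Thus $\partial\varphi(O')\subset\nabla P_1(O')$, and
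\[
|\partial\varphi(O')|\le\det(1+\nabla^2P)\,|O'|\le(1+\Delta P/d)^d\,|O'|<|O'| .
\]
This is a contradiction. So $\hat\phi_1$ is subharmonic, and the same proof applies to $\hat\phi_2$.

\emph{Step 3: the suprema $\mu_i=\sup\hat\phi_i$ satisfy $\mu_1+\mu_2\le0$.} Consider $e^{\phi_2(y)}=\eta+\sum_xs(x-y)u_x$. By \eqref{eq:displacement}, the rows at distance more than $C\sqrt m$ from $y$ contribute a vanishing fraction. By (a), there is a row $x$ at distance $o(\sqrt m)$ from $y$. For this row, $\eta\le(\eta^2+\|X_x\|^2)u_x\le e^{o(m)}u_x$ by (b). Hence (a) and (d) give
\[
\hat\phi_2(y)\le\sup_x\big(-\hat\phi_1(x)-|x-y|^2/2\big)\le-\mu_1+g^*(y),
\]
where $g=\mu_1-\hat\phi_1\in[0,6]$ and $g^*(y)=\sup_{|x-y|\le4}g(x)$.

Let $\hat p_\tau$ be the heat kernel on $\R^d$. We have $\hat\phi_i(x)\le\hat\phi_i(\hat p_\tau(\cdot-x))$ and $\|\hat p_\tau(\cdot-x)-\hat p_\tau\|_1\to0$ as $\tau\to\infty$. So $\hat\phi_i(\hat p_\tau)\to\mu_i$. In particular $g(\hat p_\tau)\to0$. As $g$ is nonnegative, bounded and Lipschitz, also $g^*(\hat p_\tau)\to0$. Averaging the last display gives $\mu_2\le-\mu_1$.

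\emph{Step 4: conclusion.} Let $f\ge0$ be continuous with compact support, and let $f_m=m^{-d/2}f(\cdot/\sqrt m)$. At the position of each row we have $\phi_2(x)\ge\log u_x$. Therefore
\[
\tE\sum_xf_m(x)\phi_2(x)\ge-\lambda\int f_m(x)\,\E[H(\omega+x)\log Q_x]\di x=-\lambda\tE\Phi_1(f_m)+o(m).
\]
In the last step we used the Cauchy--Schwarz inequality with $|D_xH|\le H$, \eqref{eq:influence} and \eqref{eq:tail}. By Lemma \ref{lem:Harris}, the moments of $\sum_xf_m(x)$ under $\tP$ are bounded. So we may divide by $m$ and pass to the limit, using (a). We find that $(\hat\phi_1+\hat\phi_2)(f)$ has nonnegative expectation. Since $\hat\phi_1+\hat\phi_2\le\mu_1+\mu_2\le0$, it follows that $\hat\phi_1\equiv\mu_1$ and $\hat\phi_2\equiv-\mu_1$.
\end{proof}

\subsection{Large scales and the Ward identity}

We set $\Psi=(\Phi_1-\Phi_2)/2$.

\begin{lem}[Ward identity]\label{lem:Ward}
For every admissible sequence and $m\le\tau\le L^2$,
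\begin{equation}\label{eq:Ward}
\lambda\frac{\mathrm d}{\mathrm d\tau}\tE\Psi(p_\tau)=\tE\big[W(p_\tau)-q(p_\tau)\big]+O\big((m/\tau)^{3/2}+(m/\tau)^{1/2}\mathcal R_\tau\big),
\end{equation}
where $\mathcal R_\tau=S^{2/9}\tau^{-d/9}$. If $|D_zH|\lesssim g(z)H$ for a deterministic function $g$, we may take $\mathcal R_\tau=\int w_\tau g$ instead.
\end{lem}

\begin{proof}
Let $f=p_\tau$. We have $|\nabla^kf|\lesssim\tau^{-k/2}w_\tau$ and $w_\tau(x')\le w_\tau(x)(1+|x-x'|/\sqrt\tau)^{d+1}$. Apply the trapezoid rule to $f$ on the segment from $x$ to each periodic copy $\tilde y$ of $y$. Then average with the weights $e^{-|x-\tilde y|^2/2}/s(x-y)$. Under these weights, $\tilde y-x$ has mean $\nabla\log s(x-y)$ and $k$-th moment $O((1+|x-y|)^k)$. With $\delta_z(z')=\nabla\log s(z-z')$, we obtain
\begin{equation}\label{eq:trapezoid}
f(x)-f(y)=-\tfrac12\nabla f(x)\cdot\delta_x(y)+\tfrac12\nabla f(y)\cdot\delta_y(x)+\rho_x(y).
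\end{equation}
Put $r_x=-\frac12\nabla f(x)\cdot\delta_x+\rho_x$ and $r_y=\frac12\nabla f(y)\cdot\delta_y$. The error of the trapezoid rule is of third order, so
\begin{align*}
|\rho_x(y)|&\lesssim(m/\tau)^{3/2}\,w_\tau(x)\,(1+|x-y|/\sqrt m)^{d+4},\\
|r_z(z')|&\lesssim(m/\tau)^{1/2}\,w_\tau(z)\,(1+|z-z'|/\sqrt m)^{d+4}.
\end{align*}
By \eqref{eq:conservation}, \eqref{eq:trapezoid} and the Mecke formula,
\[
\tE[W(f)-q(f)]=\lambda\int\E\big[(H+D_zH)J_z(r_z)\big]\di z .
\]
Differentiating \eqref{eq:Schur} in the position of the new point gives $\E_\xi J_x(\delta_x)=\nabla\Phi_1(x)$ and $\E_\xi J_y(\delta_y)=\nabla\Phi_2(y)$. After an integration by parts,
\[
\tE[W(f)-q(f)]=\lambda\tE\Psi(\Delta f)+\lambda\int\E[HJ_x(\rho_x)]\di x+\lambda\int\E[D_zH\,J_z(r_z)]\di z .
\]
The first term is the left side of \eqref{eq:Ward}. The second is $O((m/\tau)^{3/2})$ by \eqref{eq:J} and \eqref{eq:displacement}.

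For the third term, write $|J_z(r_z)|=(m/\tau)^{1/2}w_\tau(z)Y_z$. The same two bounds give $\E_\xi Y_z^a\lesssim\Xi_z^{a(d+4)}$ for $a<2$. With $a=1$, this proves the last claim of the lemma. In general, H\"older's inequality gives
\[
\int w_\tau\E[|D_zH|Y_z]\di z\le\Big(\int w_\tau\E|D_zH|\di z\Big)^{4/9}\Big(\int w_\tau\E\big[|D_zH|Y_z^{9/5}\big]\di z\Big)^{5/9}.
\]
The first factor is $O(S^{2/9}\tau^{-d/9})$ by \eqref{eq:influence}. It remains to bound the second factor by a constant. For rows this follows from $|D_xH|\le H$. For columns we have $|D_yH|\le H(\omega+y)$. Since $\frac95\cdot\frac{25}{24}<2$, the last condition of Definition \ref{def:adm} yields
\[
\E_\xi\big[H(\omega+y)Y_y^{9/5}\big]\lesssim\Xi_y^{2d+8}\,\E_\xi H(\omega+y),
\]
and \eqref{eq:Xi} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
We first bound $\tE\Psi(p_{L^2})$. By \eqref{eq:theta} and Lemma \ref{lem:flat}, uniformly in $x$,
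\[
\tE\Psi(x)=\tE\big[\phi_1(x)^+-\phi_2(x)^+\big]+o(m).
\]
The functions $t^+$ and $e^t-t^+$ are nondecreasing. So Lemma \ref{lem:Harris} and the symmetry between rows and columns give
\[
0\le\tE\big[\phi_1(x)^+-\phi_2(x)^+\big]\le\tE\big[e^{\phi_1(x)}-e^{\phi_2(x)}\big].
\]
Since $q(1)=W(1)$, we have $\int(e^{\phi_1}-e^{\phi_2})=-\eta^{-1}W(1)\int s$. Using $p_{L^2}\lesssim L^{-d}$, \eqref{eq:W} and \eqref{eq:range}, we get
\[
\tE\Psi(p_{L^2})\le C\eta^{-1}L^{-d}\big(\sqrt S\,L^{d/2}+S\big)+o(m)=o(m).
\]

Now fix $\kappa\ge1$ and integrate \eqref{eq:Ward} from $\kappa m$ to $L^2$. By Lemma \ref{lem:Harris}, $\tE q(p_\tau)\le\E q(p_\tau)=0$. With \eqref{eq:W} we obtain
\[
\tE\Psi(p_{\kappa m})\le o(m)+C\int_{\kappa m}^\infty\Big(\frac{\sqrt S}{\tau^{d/4}}+\frac{m^{3/2}}{\tau^{3/2}}+\frac{\sqrt m\,S^{2/9}}{\tau^{1/2+d/9}}\Big)\di\tau .
\]
As $d\ge5$ and $S\le m^{3/2}$, the integral is $O(m^{1/2}+\kappa^{-1/2}m+m^{7/9})$. By Lemma \ref{lem:flat} and \eqref{eq:tail}, the left side equals $\tE\sup_{|x|\le\sqrt m}\phi_1(x)+o(m)$. Since $\kappa$ is arbitrary, the claim follows.
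\end{proof}

\section{Proofs of the main results}

Let $M(A)=\log\E e^{A\phi_1(0)}$. We first note that, under \textbf{(G)} and for $d\ge4$,
\begin{equation}\label{eq:lower}
\E e^{-A\phi_1(0)}\le e^{CA^2}\big(1+e^{M(2A)/2}\big)\qquad\text{for }A\ge1/2 .
\end{equation}
Indeed, the event $\cY=\emptyset$ contributes $e^{-\lambda L^d}\eta^{-A}\le e^{CA^2}$. Otherwise $e^{\phi_1(0)}\ge s(y)v_y$ for the column $y$ closest to zero. By the Mecke formula and the Cauchy--Schwarz inequality, this case contributes at most
\[
\lambda\int e^{A|y|^2/2-c|y|^d}\,(\E Q_y^{2A})^{1/2}\di y .
\]
Now \eqref{eq:lower} follows from \eqref{eq:theta}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that $\Lambda=\sup_{A\in\mathbb N}A^{-3}M(A)$ is bounded above uniformly in $L$ and $\eta$. Suppose that $\Lambda\to\infty$ along a sequence. From $v_y\le1/\eta$ we get $M(A)\le A\log(1/\eta)+CA^2$. So the supremum is attained at some $A$, which we fix. Put
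\[
m_0=M(A)/A=\Lambda A^2,\qquad m=512\,m_0 .
\]
Then $m\to\infty$, $A=o(\sqrt m)$ and $m\lesssim\log L$. By maximality,
\begin{equation}\label{eq:doubling}
M(kA)\le k^3Am_0\qquad\text{for }k\in\mathbb N .
\end{equation}
Together with \eqref{eq:lower}, this gives $\E e^{A|\phi_1(0)|}\le e^{Am}$.

We cannot use $e^{A\phi_1(0)}$ as a density, because it may be too sensitive to the entries of a single column. Instead we insert many rows and take a small power. Let $B$ be the ball of radius $m^{1/3}$ around zero. Let $\xf=(x_1,\dots,x_N)$ consist of $N=200A$ independent rows, uniformly distributed in $B$. We write $\E_{\xf}$ for the expectation over their positions and entries, and define
\[
H_0=\E_{\xf}\Big(\frac{Z(\omega+\xf)}{Z(\omega)}\Big)^{1/100},\qquad H=\frac{H_0}{\E H_0}.
\]
The quotient equals $\prod_iQ_{x_i}(\omega+x_1+\dots+x_{i-1})$. Hence $H_0$ is increasing. Each factor is at most $Q_{x_i}(\omega)$, so Jensen's inequality gives
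\begin{equation}\label{eq:Hupper}
H_0\le\frac1{|B|}\int_Be^{2A\phi_1(x)}\di x .
\end{equation}

Next we bound $\E H_0$ from below. By monotonicity, the $i$-th factor is at least $\theta_i\exp(\inf_B\phi_1)$, where $\phi_1$ is evaluated in $\omega+\xf$ and $\theta_i$ obeys \eqref{eq:theta} conditionally on $\omega$ and the earlier rows. The Cauchy--Schwarz inequality gives
\[
\Big(\E\exp\big(A\inf_B\phi_1(\omega+\xf)\big)\Big)^2\le C^N\,\E H_0 .
\]
With $n=|\cX\cap B|$, the law of $\omega+\xf$ has density $n(n-1)\cdots(n-N+1)(\lambda|B|)^{-N}$ with respect to $\P$. Consider the event
\[
\mathcal G=\{n\ge\lambda|B|/2\}\cap\{\Xi_0\le4d+3\}.
\]
On $\mathcal G$ the density is at least $4^{-N}$. Also $|\nabla\phi_1(0)|\lesssim\sqrt m$ by \eqref{eq:displacement}, so that $\inf_B\phi_1\ge\phi_1(0)-Cm^{5/6}$ by convexity. Since $|B|\gtrsim m^{5/3}$, we have $\P(\mathcal G^c)\lesssim e^{-Am}$. By \eqref{eq:doubling}, it follows that $\E[e^{A\phi_1(0)}\one_{\mathcal G^c}]\lesssim1$. Altogether,
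\begin{equation}\label{eq:Hlower}
\log\E H_0\ge2Am_0(1-o(1)).
\end{equation}
In particular, $\E H^4\le e^{M(8A)}\le e^{Am}$.

To check the last condition of Definition \ref{def:adm}, note that
\[
H_0(\omega+y)=\E_{\xf}\Big(\frac{Z(\omega+\xf)}{Z(\omega)}\cdot\frac{Q_y(\omega+\xf)}{Q_y(\omega)}\Big)^{1/100}.
\]
The entries of $y$ enter the bracket only through a factor $\theta'/\theta$, where both variables obey \eqref{eq:theta}. The moments of $\theta'/\theta$ of order $\pm1/4$ are bounded. Hence the mean and the $L^{25}$ norm of $(\theta'/\theta)^{1/100}$ are both of order one, and the condition follows from Minkowski's inequality.

So the sequence is admissible. By \eqref{eq:Hupper}, $\E H\log H\ge0$ and \eqref{eq:Hlower},
\[
\tE\sup_B\phi_1\ge\frac{\tE\log H_0}{2A}\ge\frac{\log\E H_0}{2A}\ge(1-o(1))\frac m{512}.
\]
This contradicts Proposition \ref{pro:key}. We have shown that $M(A)\le CA^3$ for all $A\in\mathbb N$.

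Part (i) now follows from
\[
\E^0u_0^{-A}=\E Q_0^A\le A!\,e^{M(A)},\qquad \lambda\,\E^0u_0^A\int s^A=\E\sum_xs(x)^Au_x^A\le e^{M(A)} .
\]
For part (ii), the Mecke formula and (i) give
\[
\int\frac{\eta^2}{E+\eta^2}\,\nu(\mathrm dE)=\eta\,\E^0u_0\sim\eta .
\]
Thus $\nu([0,E])\lesssim\sqrt E$ for all $E\ge L^{-d}$. By this bound, the region $E>\kappa\eta^2$ contributes at most $C\eta\kappa^{-1/2}$ to the integral. For a large constant $\kappa$ we get $\nu([0,\kappa\eta^2])\gtrsim\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deloc}]
We may assume $E\le1$. If $E\le\eta^2$, then $|\psi_x|^2\le2\eta u_x$. We apply Theorem \ref{thm:main}(i) with a large $a$, the Mecke formula, and a union bound over dyadic $\eta$ in the range \eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:four}]
Consider a sequence with $t=\log(1/\eta)\to\infty$. We may assume $\E^0u_0\le\eta^{-1/2}$. Let $T=\eta^{-1/12}$ and $f=\int_{t^3}^Tp_\tau\di\tau$. Then $\|f\|_\infty\le1$ and $\|f\|_2^2\sim t$. For a small constant $\gamma>0$, let $H$ be proportional to $e^{-\gamma W(f)}$. This is admissible with $A=1$ and $m=2t$. It satisfies
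\[
|D_zH|\lesssim f(z)H,\qquad\log\E H^2\le C\gamma^2\|f\|_2^2,\qquad-\tE W(f)\ge2\lambda\gamma\|f\|_2^2 .
\]
We integrate \eqref{eq:Ward} from $t^3$ to $T$, with $\mathcal R_\tau=\int w_\tau f\lesssim\sqrt t/\tau$. The total error is $O(1)$. By Lemma \ref{lem:Harris}, $\tE\Psi(p_T)\ge0$. Moreover, $-q(f)\le Y$ for $Y=\eta\sum_yf(y)v_y\le\sum_yf(y)$, and
\[
\tE Y\le\|H\|_2\,\|Y\|_1^{1/3}\,\|Y\|_4^{2/3}\lesssim T\,(T\eta^{1/2})^{1/3}\,T^{2/3}=1 .
\]
Hence $\tE\Psi(p_{t^3})\ge2\gamma\|f\|_2^2-C$. For small $\gamma$, Jensen's inequality and translation invariance give
\[
\log\E e^{\Psi(0)/2}\ge\log\E e^{\Psi(p_{t^3})/2}\ge\tfrac12\tE\Psi(p_{t^3})-\log\E H^2\ge ct-C .
\]
On the other hand, the Cauchy--Schwarz inequality and \eqref{eq:lower} with $A=1/2$ give $\E e^{\Psi(0)/2}\lesssim1+\E e^{\phi_1(0)}\lesssim1+\E^0u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Jacobi's formula for the minors of an inverse matrix gives
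\[
D_0D_yF=\log\Big(1+\frac{|G_{0y}|^2}{u_0v_y}\Big)=:k_y ,
\]
where the right side is evaluated with both points present. By Parseval's identity and Proposition \ref{pro:IR}, for $d\ge3$,
\[
\int K_2\,p_{R^2}\le\frac1{L^d}\sum_k\hat K(k)e^{-R^2|k|^2}\lesssim R^{2-d}+\eta^{-2}L^{-d}.
\]
This proves (i).

For (ii), we first show that
\begin{equation}\label{eq:free}
-CL^d\le\E F\le CL^d .
\end{equation}
The upper bound follows from $F\le\tr XX^*$. It also holds with $s$ replaced by $s^\beta$. For the lower bound we use the following result \cite{GT}: for $d\ge3$, two independent uniform samples of size $n$ in $[0,1]^d$ can be matched with expected sum of squared distances $O(n^{1-2/d})$. We match $\min\{|\cX|,|\cY|\}$ rows and columns in this way and set all other variances to zero. By \eqref{eq:convex} this decreases $\E F$. Since $\log s(x)\ge\log s_0(0)-\alpha|x|^2$, the matched pairs contribute at least $-CL^d$. The unmatched points contribute at least $-CL^{d/2}\log(1/\eta)$. This proves \eqref{eq:free}.

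We draw two consequences. First, $\partial F/\partial\log\eta=\eta\tr U+\eta\tr V$ is nondecreasing in $\eta$. Comparing $\eta$ with $1$ in \eqref{eq:free} gives
\begin{equation}\label{eq:atom}
\E\,\eta e^{-\phi_1(0)}\le\eta\,\E^0u_0\lesssim1/\log(1/\eta).
\end{equation}
Second, comparing $s$ with $s^\beta$ and using the convexity in \eqref{eq:convex} gives $\E^0\sum_yj_{0y}\log(s^*/s(y))\lesssim1$. Let $\Sigma=(s(y)^{1/2}V_{yy'}s(y')^{1/2})_{y,y'}$. Gaussian integration yields
\[
\E_\xi\, j_{0y}(\omega+0)=\int_0^\infty\Big(\frac{\Sigma}{1+\sigma\Sigma}\Big)_{yy}\E_\xi e^{-\sigma Q_0}\di\sigma\ge\frac1{2e}\,e^{-\phi_1(0)}s(y)v_y ,
\]
where we restricted the integral to $\sigma\le e^{-\phi_1(0)}$. Hence $\E\avg{\log(s^*/s)}_0\lesssim1$. Together with \eqref{eq:atom}, this shows that $\avg{\one(|y|\le R)}_0\ge1/2$ with probability at least $1-\eps/2$, if $R$ is large and $\eta$ is small.

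Finally, $v_y(\omega+0)=v_y(\omega)e^{-k_y}$ and $u_0(\omega+0)=e^{-\phi_1(0)}/\theta_0$. On the event above, the configuration $\omega+0$ therefore satisfies
\[
s^*\sum_{|y|\le R}u_0v_y\ge\frac1{2\theta_0}\exp\Big(-\sum_{|y|\le R}k_y\Big).
\]
The variable $\theta_0$ and the number of columns with $|y|\le R$ have bounded expectations. By (i) and the Mecke formula, so does $\sum_{|y|\le R}k_y$. Markov's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alt} J.~Alt, \emph{Singularities of the density of states of random Gram matrices}, Electron. Commun. Probab. \textbf{22} (2017), arXiv:1708.08442.
\bibitem{AEK} J.~Alt, L.~Erd\H os and T.~Kr\"uger, \emph{Local law for random Gram matrices}, Electron. J. Probab. \textbf{22} (2017).
\bibitem{AST} L.~Ambrosio, F.~Stra and D.~Trevisan, \emph{A PDE approach to a 2-dimensional matching problem}, Probab. Theory Related Fields \textbf{173} (2019).
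\bibitem{BC} S.~G. Bobkov and G.~P. Chistyakov, \emph{Bounds on the maximum of the density for sums of independent random variables}, J. Math. Sci. \textbf{199} (2014).
\bibitem{CLPS} S.~Caracciolo, C.~Lucibello, G.~Parisi and G.~Sicuro, \emph{Scaling hypothesis for the Euclidean bipartite matching problem}, Phys. Rev. E \textbf{90} (2014), 012118.
\bibitem{DPS} M.~Disertori, H.~Pinson and T.~Spencer, \emph{Density of states for random band matrices}, Comm. Math. Phys. \textbf{232} (2002).
\bibitem{DYYY} S.~Dubova, F.~Yang, H.-T. Yau and J.~Yin, \emph{Delocalization of non-mean-field random matrices in dimensions $d\ge3$}, preprint (2025).
\bibitem{Dyson} F.~J. Dyson, \emph{The dynamics of a disordered linear chain}, Phys. Rev. \textbf{92} (1953), 1331.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. \textbf{50} (1976).
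\bibitem{Gade} R.~Gade, \emph{Anderson localization for sublattice models}, Nucl. Phys. B \textbf{398} (1993), 499.
\bibitem{GHO} M.~Goldman, M.~Huesmann and F.~Otto, \emph{Quantitative linearization results for the Monge--Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{74} (2021), arXiv:1905.09678.
\bibitem{GT} M.~Goldman and D.~Trevisan, \emph{Convergence of asymptotic costs for random Euclidean matching problems}, Probab. Math. Phys. \textbf{2} (2021).
\bibitem{Harris} T.~E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960).
\bibitem{KV} M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups}, Comm. Math. Phys. \textbf{352} (2017).
\bibitem{KR} T.~Kr\"uger and D.~Renfrew, \emph{Singularity degree of structured random matrices}, arXiv:2108.08811.
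\bibitem{LY} X.~Lai and F.~Yang, \emph{Localization lengths for two-dimensional random band matrices: exponential lower bounds}, arXiv:2609.24426.
\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.
\bibitem{MDH} O.~Motrunich, K.~Damle and D.~A. Huse, \emph{Particle-hole symmetric localization in two dimensions}, Phys. Rev. B \textbf{65} (2002), 064206.
\bibitem{OPK} P.~M. Ostrovsky, I.~V. Protopopov, E.~J. K\"onig, I.~V. Gornyi, A.~D. Mirlin and M.~A. Skvortsov, \emph{Density of states in a two-dimensional chiral metal with vacancies}, Phys. Rev. Lett. \textbf{113} (2014), 186803.
\bibitem{SVBO} U.~Schulz, J.~Villain, E.~Br\'ezin and H.~Orland, \emph{Thermal fluctuations in some random field models}, J. Stat. Phys. \textbf{51} (1988).
\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39} (1986).
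\end{thebibliography}

\end{document}
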